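\documentclass[reqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{maintheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition*}{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Entropy realizations and cohomology]{Furstenberg entropy realizations for groups with non-amenable cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of Nevo, the ergodic stationary spaces of a group with property (T) cannot have arbitrarily small positive Furstenberg entropy. We prove a converse, modulo amenable representations. If a finitely generated group has non-zero first cohomology in some non-amenable representation then, for each generating measure with finite second moment, every sufficiently small positive number is the entropy of an ergodic stationary space.

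If the first $\ell^2$-Betti number is positive then, for each generating measure with finite first moment, every number between zero and the random walk entropy is realized, and the Poisson boundary is generated by the harmonic functions of finite energy. Our spaces are obtained by adding Gaussian noise to the limit of a cocycle along the random walk.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix a countable group $G$ and a probability measure $\mu$ whose support generates $G$ as a semigroup. A probability $G$-space $(X,\nu)$ is \emph{stationary} when $\mu*\nu=\nu$. Its Furstenberg entropy~\cite{Fu} is
\[
  h_\mu(X,\nu)=\sum_{g\in G}\mu(g)\,D_{KL}(g\nu\,\|\,\nu),
\]
which vanishes exactly when $\nu$ is invariant. The \emph{realization problem} asks for the set $\Spec(G,\mu)$ of entropies of ergodic stationary spaces. When $\mu$ has finite entropy, the largest element of this set is the random walk entropy $h_{RW}(G,\mu)$.

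\begin{definition*}
$(G,\mu)$ has an \emph{entropy gap} if $\Spec(G,\mu)\neq\{0\}$ and $0$ is an isolated point of $\Spec(G,\mu)$. It has \emph{full realization} if $\Spec(G,\mu)=[0,h_{RW}(G,\mu)]$.
\end{definition*}

Nevo~\cite{Ne} proves that infinite groups with property (T) have an entropy gap. Hartman and Tamuz~\cite{HT} raise the question of which groups have one, and show that virtually free groups and their extensions do not. Their proof depends on the existence of lamplighter quotients.

Property (T) is equivalent to the vanishing of $H^1(G,\pi)$ for all orthogonal representations $\pi$ (see~\cite{BHV}). It is therefore natural to ask whether a cohomology class can by itself close the gap. We show that it does whenever $\pi$ is \emph{non-amenable} in the sense of Bekka~\cite{Be}, that is, whenever $\pi\otimes\pi$ has no almost invariant vectors.

\begin{maintheorem}\label{thm:gap}
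Let $G$ be a finitely generated group such that $H^1(G,\pi)\neq0$ for some non-amenable orthogonal representation $\pi$. Then for every generating measure $\mu$ with finite second moment there is an $\eps>0$ such that
\[
  [0,\eps]\subseteq\Spec(G,\mu).
\]
In particular, $(G,\mu)$ has no entropy gap.
\end{maintheorem}

Thus, for such measures, a gap forces the cohomological form of property (T) to hold in all non-amenable representations. The theorem applies to non-degenerate amalgams and to Thompson's groups $T$ and $V$. It also shows that, for finitely supported walks on infinite lattices in semisimple Lie groups, a gap is equivalent to property (T). Non-amenability cannot be weakened to weak mixing (Section~\ref{sec:sharp}).

For cohomology in the regular representation we solve the realization problem completely.

\begin{maintheorem}\label{thm:full}
Let $G$ be a finitely generated group with positive first $\ell^2$-Betti number, and let $\mu$ be a generating measure with finite first moment. Then $(G,\mu)$ has full realization.
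\end{maintheorem}

This class contains all groups with infinitely many ends and all groups of deficiency at least two. It also contains torsion groups~\cite{LO} and simple groups~\cite{OT}. To reach the top of the interval we need to know the Poisson boundary of these groups, which need not come with any geometric compactification. We identify it as follows.

\begin{maintheorem}\label{thm:poisson}
Let $G$ and $\mu$ be as in Theorem~\ref{thm:full}, let $(Z_n)$ be the $\mu$ random walk, and fix a Cayley graph of $G$. For every harmonic function $f$ of finite Dirichlet energy on this graph, $f(Z_n)$ converges almost surely. These limits generate the sigma-algebra of the Poisson boundary of $(G,\mu)$.
\end{maintheorem}

So on a Cayley graph the harmonic functions of finite energy are either all constant, or else describe the entire Poisson boundary. Theorems~\ref{thm:full} and~\ref{thm:poisson} follow from a statement about representations with $\ell^p$ coefficients (Proposition~\ref{prop:poisson}), which also gives full realization for the simple groups of Burger and Mozes.

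The construction uses neither subgroups nor quotients. Along the random walk a harmonic cocycle $b$ is a martingale. Its mean square norm grows linearly, but non-amenability makes each of its coordinates converge. The limit is a boundary of $(G,\mu)$, which we observe through Gaussian noise. This yields a one-parameter family of ergodic stationary spaces, and the main estimate (Lemma~\ref{lem:lipschitz}) is that their entropy is a Lipschitz function of the parameter.

We do not obtain a complete classification. If all the cohomology of $G$ is carried by amenable representations then both behaviors occur, and we give only a sufficient condition for the absence of a gap (Proposition~\ref{prop:realization} and Section~\ref{sec:amenable}). We also do not know whether the moment assumptions can be removed.

\subsection{Related results}

Bowen~\cite{Bo} proves full realization for the simple random walk on a free group, using Poisson bundles over invariant random subgroups. The results of~\cite{HT} use the same spaces. So do those of Hartman and Yadin~\cite{HY}, who prove full realization for finitely supported measures on free groups and for lamplighters with a Liouville base. Ron-George and Yadin~\cite{RY} treat symmetric measures with finite fourth moment on free groups and $SL_2(\Z)$. Brieussel and Zheng~\cite{BZ} treat measures with finite entropy and finite logarithmic moment on free groups, and compute the spectra of $SL_d(\R)$ and of its lattices with Furstenberg measures. Brieussel and Oppelmayer~\cite{BO} give a criterion for the continuity of entropy on Bowen's bundles.

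For nonsingular actions, with stationarity dropped, Bowen, Hartman and Tamuz~\cite{BHT1} show that a gap is equivalent to property (T); see also Danilenko~\cite{Da}. For stationary actions this equivalence is false~\cite{BHT2}. Stationarity is a real constraint on such constructions: a nonsingular Poisson suspension is stationary only if it is measure preserving~\cite{DKR}.

Several of our tools are borrowed. The affine actions on Gaussian spaces are those of Arano, Isono and Marrakchi~\cite{AIM}, although we equip them with different measures. Cocycles into non-amenable representations are used by Ozawa and Popa~\cite{OP}, and the study of a harmonic cocycle through $\pi\otimes\pi$ follows Ozawa~\cite{Oz}. Splitting a Gaussian channel into independent weaker ones is standard in information theory~\cite{GSV}. Theorem~\ref{thm:poisson} is proved by Kaimanovich's method of conditional entropy~\cite{Ka}. For reversible walks, the convergence assertion in that theorem is due to Ancona, Lyons and Peres~\cite{ALP}.

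\medskip

Section~\ref{sec:prelim} fixes notation. In Section~\ref{sec:gauss} we construct the stationary spaces and control their entropy. Theorem~\ref{thm:gap} is proved in Section~\ref{sec:gap}, and Theorems~\ref{thm:full} and~\ref{thm:poisson} in Section~\ref{sec:full}. Section~\ref{sec:examples} contains examples.

\section{Preliminaries and notation}\label{sec:prelim}

\subsection{Random walks and boundaries}

Let $g_1,g_2,\ldots$ be independent with law $\mu$, and set $Z_0=e$ and $Z_n=g_1\cdots g_n$. Moments of $\mu$ refer to the word length $|g|$ for a finite generating set. A finite first moment implies finite Shannon entropy $H(\mu)$.

A \emph{boundary} is a $G$-factor $(B,\nu)$ of the Poisson boundary. Equivalently, it is the image of the space of paths under a $G$-equivariant, shift invariant map. Boundaries are ergodic, and a function $f\in L^\infty(B,\nu)$ is determined by the harmonic function $g\mapsto\int f\,dg\nu$.

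If $H(\mu)<\infty$ then $h_{RW}(G,\mu)=\lim_nH(Z_n)/n$ is the entropy of the Poisson boundary. Every stationary space has entropy at most $h_{RW}(G,\mu)$, and the only boundary that attains this value is the Poisson boundary~\cite{KV,Ka}.

Replacing $\mu$ by $\frac12(\mu+\delta_e)$ is a time change of the walk. It preserves the stationary spaces and the Poisson boundary, and halves all Furstenberg entropies. We may therefore assume that $\mu(e)>0$, and we do so in Sections~\ref{sec:gap} and~\ref{sec:full}.

\subsection{Furstenberg entropy and mutual information}

Write $I(U;V)$ for mutual information. If $(X,\nu)$ is stationary and $x\sim\nu$ is independent of the walk, then
\begin{equation}\label{eq:info}
  I(Z_n;Z_nx)=h_{\mu^n}(X,\nu)=n\,h_\mu(X,\nu).
\end{equation}
Besides the chain rule and the data processing inequality we use two standard facts (see~\cite{PW}). First, for random variables in Polish spaces, $I(U;V)$ is lower semicontinuous under convergence in law of $(U,V)$. Second, for every probability measure $Q$,
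\begin{equation}\label{eq:golden}
  I(U;V)\le \E\, D_{KL}\big(\mathrm{law}(V\mid U)\,\|\,Q\big).
\end{equation}

\subsection{Representations and cocycles}

Representations $(\pi,\cH)$ are orthogonal, on separable real Hilbert spaces. We call $\pi$ \emph{weakly mixing} if it has no non-zero finite dimensional subrepresentation. A non-amenable representation is weakly mixing and has no almost invariant vectors. If the restriction of $\pi$ to some subgroup is non-amenable then so is $\pi$.

A \emph{cocycle} is a map $b:G\to\cH$ with $b(gh)=b(g)+\pi(g)b(h)$. It is a \emph{coboundary} if $b(g)=\pi(g)w-w$ for some $w\in\cH$. The space $H^1(G,\pi)$ consists of cocycles modulo coboundaries. We call $b$ \emph{harmonic} if
\[
  \sum_g\mu(g)\|b(g)\|^2<\infty\qquad\text{and}\qquad\sum_g\mu(g)b(g)=0.
\]

Let $\pi(\mu)=\sum_g\mu(g)\pi(g)$. For a unit vector $v$,
\[
  \|\pi(\mu)v\|^2=1-\tfrac12\sum_{g,h}\mu(g)\mu(h)\|\pi(g)v-\pi(h)v\|^2 .
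\]
Hence $\|\pi(\mu)\|<1$ whenever $\mu(e)>0$ and $\pi$ has no almost invariant vectors.

\subsection{Gaussian measures}

Let $D\subset\cH$ be a countable $G$-invariant set with dense span. We embed $\cH$ in the Polish space $\R^D$ by sending $x$ to the function $v\mapsto\ip{x}{v}$. The formula $(\pi(g)y)(v)=y(\pi(g)^{-1}v)$ extends $\pi$ to $\R^D$.

For $t\ge0$ let $\gamma_t$ be the law on $\R^D$ of the centered Gaussian process with covariance $t\ip{v}{w}$. It is $G$-invariant, and it is ergodic when $\pi$ is weakly mixing (see~\cite{KL}). For $t>0$ and $x\in\cH$, the Cameron--Martin formula gives
\begin{equation}\label{eq:cm}
  D_{KL}(\delta_x*\gamma_t\,\|\,\gamma_t)=\frac{\|x\|^2}{2t}.
\end{equation}

\section{Entropy realization for convergent cocycles}\label{sec:gauss}

\begin{definition*}
A cocycle $b:G\to\cH$ is \emph{convergent} if
\begin{enumerate}
\item $\sigma^2:=\liminf_n\frac1n\E\|b(Z_n)\|^2$ is finite, and
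\item for some countable invariant $D\subset\cH$ with dense span, $b(Z_n)$ converges almost surely in $\R^D$.
\end{enumerate}
\end{definition*}

Denote the limit by $\beta$ and its law by $\nu_b$. For each $t\geq0$, the cocycle identity shows that
\[
  g\cdot_t y=\pi(g)y+t\,b(g)
\]
is an action of $G$ on $\R^D$ by homeomorphisms. Since $b(gZ_n)=g\cdot_1b(Z_n)$, the map from paths to $\beta$ is equivariant and shift invariant. Thus $(\R^D,\nu_b)$, with the action $\cdot_1$, is a boundary. We call it the \emph{boundary of $b$}, and denote its entropy by $h_b$.

If $\beta^{(k)}=\lim_n b(g_{k+1}\cdots g_n)$, then $\beta^{(k)}$ has law $\nu_b$, is independent of $g_1,\dots,g_k$, and satisfies
\begin{equation}\label{eq:shift}
  \beta=b(Z_k)+\pi(Z_k)\beta^{(k)}.
\end{equation}
In particular $I(Z_n;\beta)=nh_b$, by Eq.~\ref{eq:info}.

The following proposition is the source of all our realization results.

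\begin{proposition}\label{prop:realization}
Let $\mu$ be a generating measure on a countable group $G$, and let $b$ be a convergent cocycle into a weakly mixing representation. Then
\[
  [0,h_b]\subseteq\Spec(G,\mu).
\]
\end{proposition}

\subsection{The noisy boundaries}

Let $W\sim\gamma_t$ be independent of the walk, set
\[
  Y_t=t\beta+W,
\]
and let $\nu_t$ be the law of $Y_t$. We equip $(\R^D,\nu_t)$ with the action $\cdot_t$. Because
\begin{equation}\label{eq:equiv}
  g\cdot_t(tx+w)=t\,(g\cdot_1x)+\pi(g)w,
\end{equation}
this space is a factor of the product of the boundary of $b$ with the measure preserving space $(\R^D,\gamma_t)$. It is therefore stationary. By Eqs.~\ref{eq:shift} and~\ref{eq:equiv}, the law of $Y_t$ given $g_1=g$ is $g\nu_t$. Hence the entropy of $\nu_t$ is
\[
  h(t)=I(g_1;Y_t).
\]

We need three lemmas, all under the hypotheses of Proposition~\ref{prop:realization}.

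\begin{lemma}\label{lem:ergodic}
$(\R^D,\nu_t)$ is ergodic for every $t\ge0$.
\end{lemma}

\begin{lemma}\label{lem:ends}
The function $h$ is non-decreasing, $h(0)=0$, and $\lim_{t\to\infty}h(t)=h_b$.
\end{lemma}

\begin{lemma}\label{lem:lipschitz}
For all $t\ge0$ and $s>0$,
\[
  h(t+s)\le h(t)+\tfrac12\sigma^2s .
\]
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:realization}]
By Lemmas~\ref{lem:ends} and~\ref{lem:lipschitz}, $h$ is finite and continuous, and takes every value in $[0,h_b)$. By Lemma~\ref{lem:ergodic} these values lie in $\Spec(G,\mu)$. The value $h_b$ is realized by the boundary of $b$.
\end{proof}

\subsection{Proofs of Lemmas~\ref{lem:ergodic} and~\ref{lem:ends}}

\begin{proof}[Proof of Lemma~\ref{lem:ergodic}]
It suffices to show that $\nu_b\times\gamma_t$ is ergodic. Let $f$ be a bounded invariant function on the product, and put $F(w)=\int f(x,w)\,d\nu_b(x)$. Invariance gives
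\[
  F(\pi(g)^{-1}w)=\int f(x,w)\,dg\nu_b(x).
\]
Averaging over $\mu$ shows that $F$ is a convex combination of its translates. These all have the same norm in $L^2(\gamma_t)$, so $F$ is invariant by strict convexity. Since $\gamma_t$ is ergodic, $F$ is a constant $c$. Thus, for almost every $w$, the harmonic function associated with $f(\cdot,w)$ is identically $c$, and so $f=c$ almost everywhere.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:ends}]
We have $Y_0=0$, so $h(0)=0$. For $t<t'$, add to $(t/t')Y_{t'}$ an independent noise with law $\gamma_{t-t^2/t'}$. The result has the same joint law with $g_1$ as $Y_t$ does. By data processing, $h(t)\le h(t')$, and likewise $h(t)\le I(g_1;\beta)=h_b$.

As $t\to\infty$ the pair $(g_1,Y_t/t)$ converges in law to $(g_1,\beta)$. Lower semicontinuity gives $h_b\le\lim_th(t)$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:lipschitz}}

Raising the parameter from $t$ to $t+s$ amounts to making a second, independent observation of $\beta$. The usual bound for a Gaussian channel is of no use here, because $\beta$ typically has infinite norm. We therefore keep the first observation as it is, and replace $\beta$ by $b(Z_n)$ in the second observation only.

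\begin{proof}[Proof of Lemma~\ref{lem:lipschitz}]
Let $W'\sim\gamma_s$ be independent of the walk and of $W$. Define
\[
  U_n=s\,b(Z_n)+W',\qquad U_\infty=s\beta+W',\qquad a_n=I(g_1;U_n\mid Y_t).
\]
The pair $(g_1,Y_t+U_\infty)$ has the law of $(g_1,Y_{t+s})$, and $U_n\to U_\infty$ almost surely. By data processing, lower semicontinuity and the chain rule,
\begin{equation}\label{eq:lsc}
  h(t+s)\le I(g_1;Y_t,U_\infty)\le\liminf_n I(g_1;Y_t,U_n)=h(t)+\liminf_n a_n .
\end{equation}

Fix $0\le k<N$ and condition on $g_1,\dots,g_k$. By Eqs.~\ref{eq:shift} and~\ref{eq:equiv},
\begin{align*}
  Z_k^{-1}\cdot_tY_t&=t\beta^{(k)}+\pi(Z_k)^{-1}W,\\
  Z_k^{-1}\cdot_sU_N&=s\,b(g_{k+1}\cdots g_N)+\pi(Z_k)^{-1}W'.
\end{align*}
Since $\gamma_t$ and $\gamma_s$ are invariant, the conditional law of
\[
  \big(g_{k+1},\,Z_k^{-1}\cdot_tY_t,\,Z_k^{-1}\cdot_sU_N\big)
\]
is the law of $(g_1,Y_t,U_{N-k})$. The group acts by bijections, so
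\[
  I(g_{k+1};U_N\mid Y_t,g_1,\dots,g_k)=a_{N-k}.
\]
Summing over $k$ with the chain rule, we get
\[
  \sum_{n=1}^Na_n=I(g_1,\dots,g_N;U_N\mid Y_t)\le I(g_1,\dots,g_N,Y_t;U_N)=I(Z_N;U_N).
\]
The last equality holds because $U_N$ is conditionally independent of $(g_1,\dots,g_N,Y_t)$ given $Z_N$. By Eq.~\ref{eq:golden} with $Q=\gamma_s$, and by Eq.~\ref{eq:cm},
\[
  I(Z_N;U_N)\le\frac s2\,\E\|b(Z_N)\|^2 .
\]
It follows that
\[
  \liminf_na_n\le\liminf_N\frac1N\sum_{n=1}^Na_n\le\tfrac12\sigma^2s,
\]
and Eq.~\ref{eq:lsc} completes the proof.
\end{proof}

\section{No entropy gap for groups with non-amenable cohomology}\label{sec:gap}

Theorem~\ref{thm:gap} follows from the next proposition, in which the moment condition is imposed on the cocycle rather than on the word length.

\begin{proposition}\label{prop:gap}
Let $b$ be a cocycle into a non-amenable representation. Suppose that $b$ is not a coboundary and that $\sum_g\mu(g)\|b(g)\|^2<\infty$. Then $\Spec(G,\mu)$ contains $[0,\eps]$ for some $\eps>0$.
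\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
Let $b$ be a cocycle into $\pi$ that is not a coboundary. If the Hilbert space is not separable, restrict to the closed span of $b(G)$, which is invariant. The cocycle identity gives $\|b(g)\|\le C|g|$ for a constant $C$, so Proposition~\ref{prop:gap} applies.
\end{proof}

\subsection{Harmonic representatives}

\begin{lemma}\label{lem:harmonic}
Under the hypotheses of Proposition~\ref{prop:gap} there is a $w\in\cH$ such that $b'(g)=b(g)+\pi(g)w-w$ is a non-zero harmonic cocycle.
\end{lemma}

\begin{proof}
Since $\|\pi(\mu)\|<1$, we may set $w=(1-\pi(\mu))^{-1}\sum_g\mu(g)b(g)$. Then $\sum_g\mu(g)b'(g)=0$. The cocycle $b'$ is square integrable because $b'-b$ is bounded, and is non-zero because $b$ is not a coboundary.
\end{proof}

\subsection{Convergence along the random walk}

\begin{lemma}\label{lem:converge}
Let $b$ be a non-zero harmonic cocycle into a non-amenable representation $(\pi,\cH)$.
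\begin{enumerate}
\item For each $v\in\cH$ the limit $\beta(v)=\lim_n\ip{b(Z_n)}{v}$ exists almost surely and in $L^2$. The map $v\mapsto\beta(v)$ is a bounded linear map from $\cH$ to $L^2$.
\item $b$ is convergent, for every choice of $D$, and $h_b>0$.
\item There is a constant $C$ such that, for every orthonormal family $e_1,\dots,e_m$,
\[
  \E\sum_{j=1}^m\beta(e_j)^2\le C(1+\log m).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Write $b(Z_n)=\sum_{k<n}d_k$, where $d_k=\pi(Z_k)b(g_{k+1})$. Harmonicity says that the $d_k$ are martingale differences. Hence $\E\|b(Z_n)\|^2=n\sigma^2$, with $\sigma^2=\E\|b(g_1)\|^2$.

Let $T=(\pi\otimes\pi)(\mu)$. By non-amenability, $\rho=\|T\|<1$. The vector $c=\E[b(g_1)\otimes b(g_1)]$ has norm at most $\sigma^2$, and $\E[d_k\otimes d_k]=T^kc$. Therefore
\begin{equation}\label{eq:decay}
  \E\ip{d_k}{v}^2=\ip{T^kc}{v\otimes v}\le\rho^k\sigma^2\|v\|^2 .
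\end{equation}
So the martingale $\ip{b(Z_n)}{v}$ has second moments at most $\sigma^2\|v\|^2/(1-\rho)$. This proves (1), and shows that $b$ is convergent.

By convergence in $L^2$, we have $\E\beta(v)=0$ and $\E[\beta(v)\mid g_1=g]=\ip{b(g)}{v}$. Since $b\ne0$ and $\mu$ is generating, the latter is non-zero for some $g\in\supp\mu$ and $v\in D$. Thus $\beta$ is not independent of $g_1$, and $h_b>0$.

Finally, by the orthogonality of martingale differences, Bessel's inequality and Eq.~\ref{eq:decay},
\[
  \E\sum_{j=1}^m\beta(e_j)^2=\sum_{k\ge0}\sum_{j=1}^m\E\ip{d_k}{e_j}^2\le\sigma^2\sum_{k\ge0}\min\{1,m\rho^k\},
\]
which gives (3).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:gap}]
Let $b'$ be given by Lemma~\ref{lem:harmonic}. By Lemma~\ref{lem:converge} it is convergent and $h_{b'}>0$. The representation is weakly mixing, so Proposition~\ref{prop:realization} gives the claim with $\eps=h_{b'}$.
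\end{proof}

\section{Full realization and the Poisson boundary}\label{sec:full}

We now give a condition under which the boundary of a cocycle is the entire Poisson boundary.

\begin{proposition}\label{prop:poisson}
Let $H(\mu)<\infty$. For $i=1,\dots,r$ let $b_i$ be a non-zero harmonic cocycle into a non-amenable representation $(\pi_i,\cH_i)$. Suppose that there are $1\le p<\infty$ and countable sets $D_i\subset\cH_i$ with dense span such that, for all $v_1\in D_1,\dots,v_r\in D_r$, the function
\begin{equation}\label{eq:lp}
  \varphi(g)=\prod_{i=1}^r\ip{\pi_i(g)v_i}{v_i}
\end{equation}
belongs to $\ell^p(G)$. Then the boundary of $b=b_1\oplus\dots\oplus b_r$ is the Poisson boundary, and $(G,\mu)$ has full realization.
\end{proposition}

Here $D$ is the $G$-orbit of $\bigcup_iD_i$, and $\beta=(\beta_1,\dots,\beta_r)$. We first deduce the two theorems.

\subsection{Groups with positive first $\ell^2$-Betti number}

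\begin{proof}[Proof of Theorems~\ref{thm:full} and~\ref{thm:poisson}]
Fix the Cayley graph given by a finite symmetric generating set $S$. Let $\cH$ be the Hilbert space of its harmonic functions of finite energy, modulo constants, where $\|f\|^2$ is the sum of $(f(x)-f(y))^2$ over all edges $\{x,y\}$. The group acts by $(\pi(g)f)(x)=f(g^{-1}x)$.

Positivity of the first $\ell^2$-Betti number implies that $\cH\neq0$~\cite{BV} and that $G$ is not amenable~\cite{CG}. The gradient embeds $\pi$ in a multiple of the regular representation. Hence $\pi\otimes\pi$ also embeds in such a multiple, and $\pi$ is non-amenable.

Define $b(g)\in\cH$ by
\[
  \ip{b(g)}{f}=f(g)-f(e)\qquad(f\in\cH).
\]
The Cauchy--Schwarz inequality along a geodesic shows that this is well defined and that $\|b(g)\|^2\le|g|$. Writing $f(gh)-f(e)$ as $(f(g)-f(e))+(f(gh)-f(g))$ shows that $b$ is a cocycle. It is non-zero and satisfies $\sum_{s\in S}b(s)=0$, so its mean square norm grows linearly along the simple random walk. Thus it is unbounded, and is not a coboundary.

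As $\mu$ has finite first moment, Lemma~\ref{lem:harmonic} provides a non-zero $\mu$-harmonic cocycle $b'(g)=b(g)+\pi(g)w-w$.

Let $D_1=\{\pi(x)b(s):x\in G,\ s\in S\}$. We have $\ip{\pi(x)b(s)}{f}=f(xs)-f(x)$, so $D_1$ has dense span. For $v=\pi(x)b(s)$, regarded as a function on $G$,
\[
  \ip{\pi(g)v}{v}=v(gxs)-v(gx),
\]
which is square summable in $g$. Proposition~\ref{prop:poisson} therefore applies to $b'$, with $r=1$ and $p=2$. This proves Theorem~\ref{thm:full}, and shows that the boundary of $b'$ is the Poisson boundary.

As in Eq.~\ref{eq:decay}, $\E\ip{\pi(Z_n)w}{f}^2\le\rho^n\|w\|^2\|f\|^2$, and so $\ip{\pi(Z_n)w}{f}\to0$ almost surely. Consequently, for every $f\in\cH$,
\[
  \lim_n\big(f(Z_n)-f(e)\big)=\lim_n\ip{b'(Z_n)}{f}+\ip{w}{f}
\]
almost surely. Hence the limits of $f(Z_n)$ exist, and generate the sigma-algebra of the boundary of $b'$. This proves Theorem~\ref{thm:poisson}.
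\end{proof}

\subsection{Proof of Proposition~\ref{prop:poisson}}

The idea is that the walk leaves a visible trace in $\beta$. With high probability, $\beta(\pi(Z_n)v)$ is not small for some $v$ in a fixed finite set. Among the exponentially many plausible values of $Z_n$, only polynomially many can have this property. Hence $\beta$ nearly determines $Z_n$. The next two lemmas supply these two steps.

\begin{lemma}\label{lem:spread}
For every $\delta>0$ and every $i$ there are a finite set $D_i'\subset D_i$ and an $\eps>0$ such that, for every function $c:D_i'\to\R$,
\[
  \P\big[\,|\beta_i(v)+c(v)|<\eps\text{ for all }v\in D_i'\,\big]\le\delta .
\]
\end{lemma}

\begin{proof}
We first note that the boundary of $b_i$ has no atoms. Otherwise its atoms of maximal mass would form a finite set, which is invariant by stationarity. By ergodicity the measure would be uniform on this set, and hence invariant. This contradicts $h_{b_i}>0$.

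By Lemma~\ref{lem:converge}(1), the variables $\beta_i(v)$ with $v\in D_i$ generate the same sigma-algebra as $\beta_i$, up to null sets. So their joint law has no atoms either.

Enumerate $D_i$ as $v_1,v_2,\ldots$. If the lemma fails, then there are numbers $c_k(j)$, for $j\le k$, with
\[
  \P\big[\,|\beta_i(v_j)+c_k(j)|<1/k\text{ for all }j\le k\,\big]>\delta .
\]
For each $j$ this forces the sequence $(c_k(j))_k$ to be bounded. Along a subsequence, $c_k(j)\to c(j)$ for all $j$. For every $m$, the event that $|\beta_i(v_j)+c(j)|\le1/m$ for all $j\le m$ then has probability at least $\delta$. These events decrease to an atom, which is a contradiction.
\end{proof}

\begin{lemma}\label{lem:few}
Let $v_i\in D_i$ and $x_i\in\cH_i$ for $i=1,\dots,r$, and let $\varphi$ be as in Eq.~\ref{eq:lp}. Let $F\subset G$ be a finite set such that $|\ip{x_i}{\pi_i(g)v_i}|\ge\eps$ for all $g\in F$ and all $i$. Then
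\[
  |F|\le\Big(\eps^{-2r}\,\|\varphi\|_p\prod_{i=1}^r\|x_i\|^2\Big)^{p}.
\]
\end{lemma}

\begin{proof}
Let $x=\bigotimes_ix_i$ and $u_g=\pm\bigotimes_i\pi_i(g)v_i$, with signs chosen so that $\ip{x}{u_g}\ge\eps^r$ for $g\in F$. By the Cauchy--Schwarz and H\"older inequalities,
\begin{align*}
  \eps^{2r}|F|^2\le\|x\|^2\Big\|\sum_{g\in F}u_g\Big\|^2
  &\le\|x\|^2\sum_{g,h\in F}|\varphi(g^{-1}h)|\\
  &\le\|x\|^2\,\|\varphi\|_p\,|F|^{2-1/p}.\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:poisson}]
By Lemma~\ref{lem:converge}, $b$ is a convergent cocycle, and $\bigoplus_i\pi_i$ is weakly mixing. In view of Proposition~\ref{prop:realization} and the facts recalled in Section~\ref{sec:prelim}, both assertions will follow from $h_b=h_{RW}(G,\mu)$. Since $nh_b=H(Z_n)-H(Z_n\mid\beta)$, it suffices to prove that $H(Z_n\mid\beta)=o(n)$.

Fix $0<\delta<1$. Choose $D_1',\dots,D_r'$ and a common $\eps$ as in Lemma~\ref{lem:spread}. The constants below may depend on $\delta$, but not on $n$. Let
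\[
  A_n=\{g\in G:\ \mu^n(g)\ge e^{-nH(\mu)/\delta}\}.
\]
Then $|A_n|\le e^{nH(\mu)/\delta}$, and $\P[Z_n\notin A_n]\le\delta$ by Markov's inequality. Consider the following set, which is a function of $\beta$:
\[
  F_n=\big\{g\in A_n:\ \text{for each $i$ there is a $v\in D_i'$ with }|\beta_i(\pi_i(g)v)|\ge\eps\big\}.
\]

\emph{The set $F_n$ is likely to contain $Z_n$.} By Eq.~\ref{eq:shift},
\[
  \beta_i(\pi_i(Z_n)v)=\ip{b_i(Z_n)}{\pi_i(Z_n)v}+\beta_i^{(n)}(v),
\]
where $\beta_i^{(n)}$ is a copy of $\beta_i$ independent of $Z_n$. Conditioning on $Z_n$ and applying Lemma~\ref{lem:spread} for each $i$, we obtain
\[
  \P[Z_n\notin F_n]\le(r+1)\delta .
\]

\emph{The set $F_n$ is likely to be small.} Let $V_i$ be the span of the vectors $\pi_i(g)v$, for $g\in A_n$ and $v\in D_i'$. Let $x_i\in V_i$ be the random vector with $\ip{x_i}{u}=\beta_i(u)$ for $u\in V_i$. Since $\log\dim V_i=O(n)$, Lemma~\ref{lem:converge}(3) gives $\E\|x_i\|^2=O(n)$. Hence, with probability tending to one, $\|x_i\|^2\le n^2$ for all $i$. On this event, apply Lemma~\ref{lem:few} to each of the finitely many tuples in $D_1'\times\dots\times D_r'$. This gives $|F_n|\le Cn^{2rp}$ for a constant $C$.

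Let $\cA$ be the event that $Z_n\notin F_n$ or $|F_n|>Cn^{2rp}$. For large $n$ we have $\P[\cA]\le(r+2)\delta$. Conditioning on whether $\cA$ occurs,
\[
  H(Z_n\mid\beta)\le\log2+\log(Cn^{2rp})+\P[\cA]\,H(g_1,\dots,g_n\mid\cA).
\]
The entropy of a law is at most its cross entropy with respect to any other law. So the last term is at most
\[
  \sum_{k=1}^n\E\big[-\log\mu(g_k)\,;\,\cA\big]\le n\,\omega\big((r+2)\delta\big),
\]
where $\omega(a)$ is the supremum of $\E[-\log\mu(g_1)\,;\,\mathcal B]$ over events $\mathcal B$ of probability at most $a$. Therefore
\[
  \limsup_n\frac1nH(Z_n\mid\beta)\le\omega\big((r+2)\delta\big).
\]
Since $H(\mu)<\infty$, the variable $-\log\mu(g_1)$ is integrable, and the right hand side tends to zero with $\delta$.
\end{proof}

\section{Examples}\label{sec:examples}

In this section all groups are finitely generated and all measures are generating.

\subsection{Groups acting on trees}

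Call an action on a countable simplicial tree \emph{non-elementary} if some non-abelian free subgroup acts freely. This holds for the Bass--Serre tree of an amalgam $A*_CB$ with $[A:C]\ge2$ and $[B:C]\ge3$, and for that of a non-ascending HNN extension.

\begin{corollary}
Let $\mu$ have finite first moment.
\begin{enumerate}
\item If $G$ has a non-elementary action on a tree, then $\Spec(G,\mu)$ contains $[0,\eps]$ for some $\eps>0$.
\item If $G$ has non-elementary actions on trees $T_1,\dots,T_r$, and every tuple of edges, one from each tree, has finite stabilizer, then $(G,\mu)$ has full realization.
\end{enumerate}
\end{corollary}

\begin{proof}
Let $\pi$ be the representation on antisymmetric $\ell^2$ functions on oriented edges. Its restriction to the free subgroup is a multiple of the regular representation, so $\pi$ is non-amenable. Fix a vertex $o$, and let $b(g)$ be the unit flow along the geodesic from $o$ to $go$. This is an unbounded cocycle with $\|b(g)\|^2=d(o,go)\le C|g|$. Proposition~\ref{prop:gap} gives (1).

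For (2), let $D_i$ consist of the unit flows on single edges of $T_i$. The functions in Eq.~\ref{eq:lp} are then finitely supported. Apply Lemma~\ref{lem:harmonic} and Proposition~\ref{prop:poisson}.
\end{proof}

Part (2) applies to the simple lattices in products of two trees constructed by Burger and Mozes~\cite{BM}.

\subsection{Thompson's groups and lattices}

Farley~\cite{Fa} constructs a proper cocycle of Thompson's group $V$ into $\ell^2(\Omega)$, where $\Omega$ is the set of restrictions of elements of $V$ to a fixed dyadic interval. Evaluation at a point maps $\Omega$ equivariantly to the Cantor set, on which neither $T$ nor $V$ preserves a probability measure. Hence $\Omega\times\Omega$ has no invariant mean for either group, and $\ell^2(\Omega)$ is non-amenable. So Theorem~\ref{thm:gap} applies to $T$ and $V$.

\begin{corollary}
Let $G$ be an infinite lattice in a connected semisimple Lie group with finite center, and let $\mu$ have finite second moment. Then $(G,\mu)$ has an entropy gap if and only if $G$ has property (T).
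\end{corollary}

\begin{proof}
One direction is Nevo's theorem. If $G$ does not have property (T), then the Lie group has a center-free quotient $L$ that is locally isomorphic to $SO(n,1)$ or $SU(n,1)$. The image of $G$ in $L$ is Zariski dense, and so $G$ has a non-abelian free subgroup $F$ that embeds discretely in $L$.

The group $L$ has a proper cocycle into a non-trivial irreducible unitary representation $\pi$ (see~\cite{Sh}). Such a representation has a dense set of $L^p$ coefficients for some $p<\infty$~\cite{Co}. Hence, regarded as an orthogonal representation, it has a tensor power contained in a multiple of the regular representation of $L$. It follows that $\pi$ is non-amenable on $F$, and therefore on $G$. The cocycle is unbounded on $F$, so Theorem~\ref{thm:gap} applies.
\end{proof}

\subsection{Amenable representations}\label{sec:amenable}

Proposition~\ref{prop:realization} requires only weak mixing, and so applies to some amenable groups as well. The representation $\ell^2(\Omega)$ is weakly mixing for every infinite transitive $G$-set $\Omega$. In both examples below we take $D=\{\delta_\omega:\omega\in\Omega\}$.

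\begin{corollary}
Suppose that some Schreier graph of $G$ carries a non-constant harmonic function of finite energy. Then, for every symmetric finitely supported $\mu$, the set $\Spec(G,\mu)$ contains $[0,\eps]$ for some $\eps>0$.
\end{corollary}

\begin{proof}
Let $\Omega$ be the vertex set, which must be infinite. The hypothesis does not depend on the finite generating set or on its weights, and it implies the existence of a bounded such function (see~\cite{So}). So there is a bounded, non-constant, $\mu$-harmonic $f$ of finite energy on $\Omega$.

Then $b(g)=f(g^{-1}\,\cdot)-f$ is a non-zero harmonic cocycle into $\ell^2(\Omega)$. Its coordinates $f(Z_n^{-1}\omega)-f(\omega)$ are bounded martingales. As in the proof of Lemma~\ref{lem:converge}, $b$ is convergent and $h_b>0$. Now apply Proposition~\ref{prop:realization}.
\end{proof}

For lamplighters, Hartman and Tamuz~\cite{HT} realize a dense set of entropies below the entropy $h_{\mathrm{conf}}(G,\mu)$ of the boundary of limit lamp configurations, assuming that the walk on the base is Liouville. Under a first moment condition we obtain the whole interval, without the Liouville assumption.

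\begin{corollary}
Let $G=L\wr\Gamma$, and let $\mu$ have finite first moment and project to a transient walk on $\Gamma$. Then $[0,h_{\mathrm{conf}}(G,\mu)]\subseteq\Spec(G,\mu)$.
\end{corollary}

\begin{proof}
Let $g=(f,\gamma)$ act on $\Omega=\Gamma\times L$ by $g(x,l)=(\gamma x,f(\gamma x)l)$. Let $A=\Gamma\times\{e\}$, so that $gA$ is the graph of $f$. The cocycle $b(g)=1_{gA}-1_A$ satisfies $\|b(g)\|^2=2|\supp f|\le C|g|$, and so $\E\|b(Z_n)\|^2=O(n)$. Each lamp almost surely changes only finitely many times~\cite{Ka91}. Thus $b$ is convergent, and its boundary is the space of limit configurations. Apply Proposition~\ref{prop:realization}.
\end{proof}

\subsection{Weak mixing is not enough}\label{sec:sharp}

Let $G_1=SL_3(\Z)$ and $G_2=\Z\wr\Z$, with lazy simple random walks $\mu_1$ and $\mu_2$. Let $G=G_1\times G_2$ and $\mu=\mu_1\times\mu_2$. The lamp configuration is an unbounded cocycle of $G$ into the weakly mixing representation $\ell^2(\Z)$. Nevertheless, $(G,\mu)$ has an entropy gap.

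Indeed, $h_{RW}(G_2,\mu_2)=0$~\cite{KV}, so the Poisson boundary of $(G,\mu)$ is that of $(G_1,\mu_1)$. Let $(X,\nu)$ be an ergodic stationary space. The harmonic functions $g\mapsto g\nu(A)$ do not depend on the second coordinate, and so $G_2$ preserves $\nu$. Since $G_2$ commutes with $G_1$, the $\mu_1$-entropy of the $G_1$-ergodic component of a point is a $G$-invariant function. It is therefore constant and equal to $h_\mu(X,\nu)$. By Nevo's theorem for $G_1$, this number is either zero or at least a positive constant that depends only on $\mu_1$.

\end{document}
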